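\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Val}{\mathrm{Val}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\bs}{\mathbf{s}}

\begin{document}
\title{Birationality of adjoint linear series and fibrations of small degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the birationality of an adjoint linear series $|K_X+L|$ can be
deduced from the degrees of $L$ on the fibers of rational fibrations of $X$
alone. The criterion has the best possible coefficients, and it extends
Reider's birationality theorem to all dimensions.
\end{abstract}
\maketitle

\section{Introduction}

The aim of this paper is to extend to arbitrary dimension the following
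theorem of Reider \cite{R}. If $L$ is a nef divisor on a smooth projective
surface $X$ with $L^{2}\geq 10$, and $|K_X+L|$ does not define a birational
map, then $X$ carries a pencil of curves $F$ with
\[
L\cdot F\leq 2.
\]
So the failure of birationality is always accounted for by a fibration, and
the numerical bounds are sharp. In dimension $n$ the standard substitute is the
criterion of Angehrn and Siu \cite{AS}. In the form given by Koll\'ar in \S 5
of \cite{Ko}, it asks that $L^{k}\cdot V>\rho_k^{k}$ for \emph{every}
$k$-dimensional subvariety $V$ through the points to be separated, where
\begin{equation}
\sum\nolimits_{k=1}^{n}2^{1/k}\,\frac{k}{\rho_k}\leq 1. \label{1.1}
\end{equation}
Fibrations of small degree have been produced by Hwang and Keum \cite{HK} from
small Seshadri constants, and by McKernan \cite{Mc} from covering families of
log canonical centers. The problem is to obtain both features of Reider's
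theorem at once, namely fibrations and sharp constants.

Throughout, $X$ is a smooth complex projective variety of dimension $n\geq1$.
By a \emph{fiber} in $X$ we mean the closure of a general fiber of a dominant
rational map $X\dashrightarrow Y$ whose general fibers are irreducible. Since
$Y$ may be a point, $X$ itself is a fiber. A linear series is \emph{birational}
if it maps $X$ birationally onto its image.

\begin{theorem}\label{main}
Let $L$ be a nef and big $\mathbb{Q}$-divisor on $X$, and let
$0<\rho_1\leq\ldots\leq\rho_n$ be real numbers such that
\[
L^{k}\cdot F\geq\rho_k^{k}
\]
for every fiber $F$ of dimension $k\geq 1$. Suppose that
\begin{equation}
\frac{2}{\rho_1}+\frac{1}{\rho_2}+\ldots+\frac{1}{\rho_n}<1. \label{1.2}
\end{equation}
Then $|K_X+M|$ is birational for every divisor $M$ such that $M-L$ is
pseudo-effective.
\end{theorem}

Thus the factors $k$ in (\ref{1.1}) disappear, and only fibers have to be
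tested. In \S 8 we show that (\ref{1.2}) is implied by every other valid
criterion of the form $\sum c_k/\rho_k<1$. We also show there that the
condition $\rho_k\geq Ck$ is sufficient with $C$ of order $\log n$, and with no
$C$ of smaller order. The theorem concerns general points only. We prove
nothing about very ampleness, and our fibrations may have base points.

Here is the application with which we began.

\begin{theorem}\label{reider}
Let $L$ be a nef divisor on $X$.

i) Suppose that $L^{n}>(n+1)^{n}$ and that $|K_X+L|$ is not birational. Then
there is a fiber $F$ of dimension $k$, $0<k<n$, with
\[
L^{k}\cdot F<(n+1)^{k}.
\]

ii) If $L$ is big, then $|K_X+(n+2)L|$ is birational.
\end{theorem}

\begin{proof}
i) If there is no such fiber, Theorem \ref{main} applies with $\rho_k=n+1$ for
$k<n$ and $\rho_n=(L^{n})^{1/n}>n+1$.

ii) The restriction of $L$ to a fiber is nef and big, so $L^{k}\cdot F\geq1$.
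Apply Theorem \ref{main} to $(n+2)L$ with all $\rho_k=n+2$.
\end{proof}

For $n=2$ the bounds in i) are exactly Reider's, and
$(\mathbb{P}^{n},\mathcal{O}(n+1))$ shows that the bound on $L^{n}$ is sharp.
Part ii) is the birational form of Fujita's very ampleness conjecture. It does
not need the restriction to fibers, and we claim no priority for it.

To prove Theorem \ref{main} we minimize a functional on the valuations whose
center contains a given point. The functional is a finite-dimensional relative
of the $H$-invariant of Fano varieties (see \cite{HL} and \cite{BLXZ}). We
borrow three more tools from K-stability. These are divisors built from bases
of sections \cite{FO}, bases adapted to two filtrations at once \cite{AZ}, and
the use by Xu and Zhuang \cite{XZ} of the summation formula for multiplier
ideals to prove uniqueness of a minimizer. As we recall it, an exponential
functional of this kind, together with a convexity estimate on the center, also
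underlies the proof of Fujita's freeness conjecture announced in \cite{O}. We
do not claim that mechanism as new, but we use no result of \cite{O}.

The minimizers are studied in \S\S 2--4, and the proof then has three steps.
In \S 5 we show that the centers of the minimizers at generic points form a
fibration. In \S 6 we cut the center down to a point by adding to the
functional terms of smaller and smaller scale. In \S 7 we see that a second
point can be separated at no extra cost.

\section{Valuations and bases}

By a \emph{valuation} we mean a real quasi-monomial valuation $v$ of
$\mathbb{C}(X)$, the trivial one included. Thus there are a smooth model
$\mu:X'\rightarrow X$ and a simple-normal-crossing divisor $E=\sum E_i$
containing the exceptional locus, such that $v$ is monomial with weights
$\alpha_1,\ldots,\alpha_e>0$ at the generic point of a component $W$ of
$E_1\cap\ldots\cap E_e$. The \emph{center} of $v$ is the closed subvariety
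$\mu(W)$, and the \emph{log discrepancy} is
\[
A(v)=\sum\nolimits_i\alpha_i\,(1+\mathrm{ord}_{E_i}K_{X'/X}).
\]
Let $\Val_x$ be the set of valuations whose center contains the closed point
$x$. For fixed $(X',E)$, the elements of $\Val_x$ which are monomial on
$(X',E)$ form a finite union $\Val_x(X',E)$ of closed simplicial cones, and $A$
is a proper piecewise linear function on it. By \S\S 4--5 of \cite{JM}, each
$v\in\Val_x$ has a \emph{retraction} $\bar v\in\Val_x(X',E)$, with
\begin{equation}
\bar v(E_i)=v(E_i)\ \text{ for all } i,\qquad A(\bar v)\leq A(v). \label{2.1}
\end{equation}

We will need the summation formula of Takagi \cite{T} and Jow and Miller
\cite{JoM}. For non-zero ideal sheaves on a smooth variety it states that
\begin{equation}
\cJ\big((\mathfrak{a}_1+\ldots+\mathfrak{a}_N)^{t}\big)
=\sum\nolimits_{t_1+\ldots+t_N=t}
\cJ\big(\mathfrak{a}_1^{t_1}\cdots\mathfrak{a}_N^{t_N}\big). \label{2.2}
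\end{equation}
As in \cite{XZ}, it allows us to ``add'' two valuations.

\begin{lemma}\label{sum}
Let $v,w\in\Val_x$ and let $G_1,\ldots,G_N$ be effective divisors on $X$. Then
there is $v'\in\Val_x$ such that
\[
A(v')\leq A(v)+A(w),\qquad v'(G_i)\geq v(G_i)+w(G_i)\ \text{ for all } i.
\]
\end{lemma}

\begin{proof}
Discard the $G_i$ with $v(G_i)+w(G_i)=0$. If none is left, the trivial
valuation will do. Otherwise choose rational numbers
$0<c_i\leq v(G_i)+w(G_i)$ and an integer $q>0$ with all $q/c_i$ integral, and
put
\[
\mathfrak{c}=\sum\nolimits_i\mathcal{O}_X\big(-(q/c_i)G_i\big).
\]
This ideal vanishes at $x$. Suppose that $\cJ(\mathfrak{c}^{t})$ is trivial at
$x$. By (\ref{2.2}) there are $t_i\geq0$ with sum $t$ such that
$G=\sum t_i(q/c_i)G_i$ is klt at $x$. Then
\[
tq\leq v(G)+w(G)\leq A(v)+A(w).
\]
So $q\cdot\mathrm{lct}_x(\mathfrak{c})\leq A(v)+A(w)$. Let $v'\in\Val_x$
compute this threshold, normalized by $v'(\mathfrak{c})=q$. Then
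$A(v')\leq A(v)+A(w)$ and $v'(G_i)\geq c_i$. By (\ref{2.1}) we may take $v'$ in
$\Val_x(X',E)$ for a fixed log resolution of $\sum G_i$. It then lies in a
compact set independent of the $c_i$, and we let $c_i$ tend to
$v(G_i)+w(G_i)$.
\end{proof}

Until \S 7 we fix a very ample divisor $H$ and write
\[
R_j=H^{0}(X,\mathcal{O}_X(jH)),\qquad
R_{\leq J}=R_0\oplus\ldots\oplus R_J .
\]
For a subvariety $V$ let $h_V(j)$ be the rank of the restriction of $R_j$ to
$V$. A \emph{basis} $\bs$ of $R_{\leq J}$ will always be a union of bases of
the $R_j$, and $\deg s=j$ for $s\in R_j$. We say that $\bs$ is \emph{adapted}
to $v$ if each of the subspaces $\{s\in R_j:v(s)\geq t\}$ is spanned by
elements of $\bs$. Two flags in a vector space can be split by a single basis.
So, given any two valuations, some basis is adapted to both.

\section{Minimizing valuations}

A \emph{parameter} is a quadruple $\theta=(\sigma,\tau,m,J)$ of positive real
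numbers, with $J$ an integer. For a valuation $v$ and a basis $\bs$ of
$R_{\leq J}$ put
\[
Z_\theta(v,\bs)=\sum\nolimits_{s\in\bs}
\exp\left(-\frac1m\left(\frac{\deg s}{\sigma}+\frac{v(s)}{\tau}\right)\right).
\]
The term of degree $0$ equals $1$, so $Z_\theta(v,\bs)\geq1$. For fixed $v$ the
sum is smallest when $\bs$ is adapted to $v$, and we then denote it by
$Z_\theta(v)$. In that case let $p_\theta(v,s)$ be the term indexed by $s$,
divided by $Z_\theta(v)$. These numbers form a probability vector, and we
define an $\mathbb{R}$-divisor
\[
D_\theta(v,\bs)=\frac1m\sum\nolimits_{s\in\bs}p_\theta(v,s)\,\mathrm{div}(s).
\]
It is numerically equivalent to $c_\theta(v)H$, where
\[
c_\theta(v)=\frac1m\sum\nolimits_{s\in\bs}p_\theta(v,s)\deg s
\]
does not depend on the adapted basis.

Now let $\theta_r=(\sigma_r,\tau_r,m_r,J_r)$ be a finite list of parameters. We
write $Z_r,p_r,D_r,c_r$ for the corresponding objects. We use a single basis of
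$R_{\leq\max J_r}$, whose elements of degree $>J_r$ are ignored in the $r$-th
term. Define
\[
\cH(v)=A(v)+\sum\nolimits_r\tau_r\log Z_r(v),\qquad
D(v,\bs)=\sum\nolimits_rD_r(v,\bs).
\]
The functional $\cH$ attains a minimum $\Phi(x)$ on $\Val_x$. This is a
boundedness argument, which we leave to the Appendix. A valuation in $\Val_x$
at which the minimum is attained is a \emph{minimizer at} $x$.

For positive probability vectors $p,p'$ let
$K(p,p')=\sum p\log(p/p')$. We recall Pinsker's inequality
\begin{equation}
2K(p,p')\geq\Big(\sum|p-p'|\Big)^{2}. \label{3.1}
\end{equation}

\begin{proposition}\label{min}
Let $v$ be a minimizer at $x$, let $\bs$ be any basis adapted to $v$, and let
$D=D(v,\bs)$.

i) We have $A(v)=v(D)$, and $A(w)\geq w(D)$ for all $w\in\Val_x$. In particular
$(X,D)$ is log canonical at $x$.

ii) Let $w$ be any valuation, not necessarily in $\Val_x$, to which $\bs$ is
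also adapted. Then
\begin{equation}
\cH(w)-\cH(v)=A(w)-w(D)+\sum\nolimits_r\tau_r\,
K\big(p_r(v,\cdot),p_r(w,\cdot)\big). \label{3.2}
\end{equation}

iii) Any two minimizers at $x$ take the same values on $R_j$, for all
$j\leq\max J_r$.
\end{proposition}

\begin{proof}
i) The function $t\mapsto\cH(tv)$ has a minimum at $t=1$, where its derivative
is $A(v)-v(D)$. Next apply Lemma \ref{sum} to $v$, $tw$ and the divisors of the
elements of $\bs$. The resulting $v'$ has $\cH(v')\geq\cH(v)$ and
$Z_r(v')\leq Z_r(v',\bs)$. So for all $t>0$
\[
0\leq tA(w)+\sum\nolimits_r\tau_r\log\sum\nolimits_s
p_r(v,s)\exp\left(-\frac{t\,w(s)}{m_r\tau_r}\right).
\]
The right-hand side vanishes at $t=0$, with derivative $A(w)-w(D)$.

ii) From the definitions,
\[
\tau_rK\big(p_r(v,\cdot),p_r(w,\cdot)\big)
=\tau_r\log Z_r(w)-\tau_r\log Z_r(v)+w(D_r)-v(D_r).
\]
Sum over $r$ and use $A(v)=v(D)$.

iii) Let $w$ be a second minimizer at $x$ and choose $\bs$ adapted to both. By
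i) and (\ref{3.2}) all the terms $K$ vanish, so $p_r(v,s)=p_r(w,s)$. The element
of degree $0$ gives $Z_r(v)=Z_r(w)$, and then $v(s)=w(s)$ for all $s\in\bs$.
Since $\bs$ is adapted to both valuations, the assertion follows.
\end{proof}

\section{The degree of the center}

Let $v$ be a valuation whose center $V$ has dimension $z\geq1$ and degree
$d=H^{z}\cdot V$. We construct a basis adapted to $v$ whose elements vanish
strongly in the directions of $V$. The construction is that of an Okounkov
semigroup (see \cite{LM}).

With the notation of \S 2, let $y'$ be a general point of $W$ and $y=\mu(y')$.
So $V$ is smooth at $y$, the map $W\rightarrow V$ is smooth at $y'$, and
$E_1,\ldots,E_e$ are the only components of $E$ through $y'$. Every $y$ in a
dense open subset of $V$ arises in this way. Choose $g_0,\ldots,g_z\in R_1$
such that $g_0(y)\neq0$ and the functions $u_i=g_i/g_0$ restrict to coordinates
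on $V$ centered at $y$. Take local coordinates
\[
(t_1,\ldots,t_e,\ u_1,\ldots,u_z,\ \zeta_1,\ldots,\zeta_{n-e-z})
\]
at $y'$, with $E_i=\{t_i=0\}$. For $0\neq s\in R_j$ expand
$\mu^{*}(s/g_0^{j})$ in monomials $t^{a}u^{b}\zeta^{c}$. Order the exponents
first by $\alpha\cdot a$, then by $|b|=\sum b_i$, and then lexicographically.
Let
\[
\nu(s)=(a(s),b(s),c(s))
\]
be the least exponent which occurs. Then $\nu(ss')=\nu(s)+\nu(s')$ and
$v(s)=\alpha\cdot a(s)$. Choosing in each $R_j$ one section for each value of
$\nu$, we obtain a basis $\bs_y$ adapted to $v$.

Let $w_\delta$ be the monomial valuation with weights $\alpha_i$ on the $t_i$,
weight $\delta>0$ on the $u_i$, and weight $0$ on the $\zeta_i$. Its center is
$y$, and for small $\delta$
\begin{equation}
A(w_\delta)=A(v)+z\delta,\qquad
w_\delta(s)=v(s)+\delta\,|b(s)|\quad(s\in\bs_y). \label{4.1}
\end{equation}

Fix $\varepsilon>0$ and a positive integer $d^{*}$. We call
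$\theta=(\sigma,\tau,m,J)$ \emph{admissible} if $J\geq d^{*}$ and
\begin{equation}
\frac1m\sum\nolimits_{s\in\bs_y}p_\theta(v,s)\,|b(s)|\geq
\frac{z\sigma}{1+\varepsilon}\,\min(d,d^{*})^{1/z} \label{4.2}
\end{equation}
for every $v$ with positive-dimensional center and all choices made above.

\begin{lemma}\label{adm}
For each $\sigma>0$ there is $m'\geq1$ with the following property. For each
$m''\geq m'$ there is $J$ such that $(\sigma,\tau,m,J)$ is admissible for all
$\tau>0$ and all $m\in[m',m'']$.
\end{lemma}

\begin{proof}
For $\gamma=(a,c)$ put
\[
B_j^{\gamma}=\{b\in\mathbb{N}^{z}:(a,b,c)\in\nu(R_j\setminus0)\},\qquad
N_j^{\gamma}=\#B_j^{\gamma}.
\]
If $s$ does not vanish on $V$, the restriction of $\mu^{*}(s/g_0^{j})$ to $W$
is a non-zero power series in $u$ alone, so $a(s)=0$ and $c(s)=0$. Hence
$N_l^{0}=h_V(l)$. Put $d_0=\min(d,d^{*})$. A general projection maps $V$
birationally to a hypersurface of degree $d$ in $\mathbb{P}^{z+1}$, so for
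$l\geq d^{*}$
\[
N_l^{0}\geq h:=\binom{l+z+1}{z+1}-\binom{l+z+1-d_0}{z+1}.
\]
Notice that $z!\,h/l^{z}\rightarrow d_0$ as $l\rightarrow\infty$.

The products of the $g_i$ show that $B_z^{0}\supseteq\{0,1\}^{z}$. So, with
$l'=l+z$,
\[
B_{j+l'}^{\gamma}+[0,1]^{z}\supseteq
\big(B_j^{\gamma}+[0,1]^{z}\big)+\big(B_l^{0}+[0,1]^{z}\big).
\]
If $N_j^{\gamma}>0$, the Brunn--Minkowski inequality gives
$(N_{j+l'}^{\gamma})^{1/z}\geq(N_j^{\gamma})^{1/z}+h^{1/z}$. Raising this to
the power $z+1$ we get
\begin{equation}
(N_{j+l'}^{\gamma})^{1+1/z}\geq(N_j^{\gamma})^{1+1/z}
+(z+1)h^{1/z}N_j^{\gamma}, \label{4.3}
\end{equation}
and this also holds if $N_j^{\gamma}=0$. Let $q=\exp(-1/(\sigma m))$ and
$\omega_\gamma=\exp(-\alpha\cdot a/(m\tau))\leq1$, and write
\[
Z=Z_\theta(v)=\sum_{j\leq J}\sum_\gamma q^{j}\omega_\gamma N_j^{\gamma},\qquad
Q=\sum_{j\leq J}\sum_\gamma q^{j}\omega_\gamma(N_j^{\gamma})^{1+1/z}.
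\]
Suppose that $J\geq l+n$ and that, for some $\eta>0$,
\begin{equation}
\sum\nolimits_{j>J-l-n}q^{j}(\dim R_j)^{2}\leq\eta. \label{4.4}
\end{equation}
Multiply (\ref{4.3}) by $q^{j}\omega_\gamma$ and sum over $\gamma$ and over
$j\leq J-l'$. This gives
\[
q^{-l'}Q\geq Q-\eta+(z+1)h^{1/z}(Z-\eta).
\]
Since $Z\geq1$ and $h\geq1$, it follows that
\begin{equation}
(q^{-l'}-1)\,Q\geq(1-2\eta)(z+1)h^{1/z}Z. \label{4.5}
\end{equation}

Among the subsets of $\mathbb{R}_{\geq0}^{z}$ of given volume, the integral of
the sum of the coordinates is smallest on a standard simplex. Applied to
$B+[0,1]^{z}$, for a set $B\subseteq\mathbb{N}^{z}$ with $N$ elements, this says
\[
\sum\nolimits_{b\in B}\left(|b|+\frac z2\right)\geq
\frac{z}{z+1}(z!)^{1/z}N^{1+1/z}.
\]
Combining this with (\ref{4.5}), the left-hand side of (\ref{4.2}) is at least
\[
z\left((1-2\eta)\,\frac{(z!\,h)^{1/z}}{m\,(\exp(l'/(\sigma m))-1)}
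-\frac1{2m}\right).
\]
As $m\rightarrow\infty$ this tends to $z\sigma(1-2\eta)(z!\,h)^{1/z}/l'$, which
in turn tends to $z\sigma(1-2\eta)d_0^{1/z}$ as $l\rightarrow\infty$. There are
only finitely many pairs $(z,d_0)$. So we can choose $\eta$, then $l$, and then
$m'$, such that (\ref{4.2}) holds whenever $m\geq m'$ and (\ref{4.4}) holds.
Given $m''$, a large $J$ satisfies (\ref{4.4}) for all $m\leq m''$.
\end{proof}

\section{Centers at generic points}

Fix a countable algebraically closed field $\Bbbk\subset\mathbb{C}$ over which
$X$ and $H$ are defined. A closed point of $X$ is \emph{generic} if it lies on
no proper subvariety defined over $\Bbbk$. There are countably many of these
subvarieties. So if an irreducible subvariety contains one generic point, then
the generic points of $X$ are Zariski dense in it.

The group $\mathrm{Aut}(\mathbb{C}/\Bbbk)$ acts transitively on the generic
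points. It also acts on valuations, preserving log discrepancies and the
dimensions of the spaces $\{s\in R_j:v(s)\geq t\}$. So it preserves $\cH$ and
the $c_r$. In particular
\begin{equation}
\Phi(x)=\Phi(y)\quad\text{for all generic points } x,y. \label{5.1}
\end{equation}
It follows that \emph{a minimizer at one generic point is a minimizer at every
generic point of $X$ which lies on its center}. From this we obtain:

\begin{theorem}\label{fib}
Let $\{\theta_r\}$ be a non-empty list of admissible parameters, and let
$1/\rho=\sum\sigma_r$. Assume that $d^{*}>((1+\varepsilon)\rho)^{z}$ for
$1\leq z\leq n$. Let $x$ be a generic point.

i) If the center $V$ of a minimizer at $x$ has dimension $z\geq1$, then
\[
H^{z}\cdot V\leq((1+\varepsilon)\rho)^{z}.
\]

ii) All minimizers at $x$ have the same center $V_x$.

iii) $V_x$ is a fiber.
\end{theorem}

\begin{proof}
i) Let $v$ be the minimizer. In \S 4 choose $y\in V$ to be a generic point of
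$X$, so that $v$ is a minimizer at $y$. Let $D=D(v,\bs_y)$. By Proposition
\ref{min}i) at $y$,
\[
A(w_\delta)-A(v)\geq w_\delta(D)-v(D).
\]
By (\ref{4.1}) and (\ref{4.2}) this gives
\[
z\geq\sum\nolimits_r\frac{z\sigma_r}{1+\varepsilon}\min(d,d^{*})^{1/z}.
\]
So $\min(d,d^{*})\leq((1+\varepsilon)\rho)^{z}<d^{*}$, and i) follows.

ii) By i) the center of any minimizer $v$ at $x$ has degree at most $d^{*}$.
It is therefore the common zero set of the elements of $R_{d^{*}}$ which vanish
on it, that is, of those with $v(s)>0$. As $d^{*}\leq J_r$, Proposition
\ref{min}iii) shows that this set of sections does not depend on $v$.

iii) By ii) we have $gV_x=V_{gx}$ for $g\in\mathrm{Aut}(\mathbb{C}/\Bbbk)$. So
the Chow point of $V_x$ is rational over the field $\Bbbk(x)\cong\Bbbk(X)$. It
defines a rational map $f$ over $\Bbbk$ from $X$ to a Chow variety, with
$f(y)=[V_y]$ for all generic $y$.

Let $y$ be generic. If $y\in V_x$, then a minimizer at $x$ is a minimizer at
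$y$, and so $V_y=V_x$. Conversely, if $V_y=V_x$ then $y\in V_x$. Thus
$f^{-1}(f(x))$ and $V_x$ contain the same generic points of $X$. Now $f(x)$ is
a generic point of the image of $f$, so the generic points of $X$ are dense in
each component of $f^{-1}(f(x))$. Hence the closure of $f^{-1}(f(x))$ is $V_x$,
and in particular the general fiber of $f$ is irreducible.
\end{proof}

\section{Cutting the center down to a point}

We now choose the parameters. Let $\varepsilon>0$ and
$0<\rho_1<\ldots<\rho_n$, and assume that
\begin{equation}
H^{k}\cdot F>((1+\varepsilon)\rho_k)^{k} \label{6.1}
\end{equation}
for every fiber $F$ of dimension $k\geq1$. Fix an integer $d^{*}$ with
$d^{*}>((1+\varepsilon)\rho_n)^{z}$ for $1\leq z\leq n$, and put
\[
\sigma_n=\frac1{\rho_n},\qquad
\sigma_k=\frac1{\rho_k}-\frac1{\rho_{k+1}}\quad(k<n).
\]
Then
\begin{equation}
\sum\nolimits_{r\geq k}\sigma_r=\frac1{\rho_k},\qquad
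\sum\nolimits_{r=1}^{n}(r+1)\sigma_r
=\frac2{\rho_1}+\frac1{\rho_2}+\ldots+\frac1{\rho_n}. \label{6.2}
\end{equation}

\begin{theorem}\label{cut}
There are admissible parameters $\theta_r=(\sigma_r,\tau_r,m_r,J_r)$,
$1\leq r\leq n$, with the following property. Let $1\leq k\leq n+1$, and let
$v$ be a minimizer at a generic point for
\[
\cH_k=A+\sum\nolimits_{r\geq k}\tau_r\log Z_r .
\]
Then:

i) The center of $v$ has dimension $<k$.

ii) $c_r(v)<(1+\varepsilon)(r+1)\sigma_r$ for all $r\geq k$.
\end{theorem}

\begin{proof}
By \S 5 it is enough to consider one generic point $x$. We use descending
induction on $k$. For $k=n+1$ there is nothing to prove. Suppose that
$\theta_n,\ldots,\theta_{k+1}$ have been chosen. Let $v^{-}$ be a minimizer for
$\cH_{k+1}$ at $x$ and let $Y$ be its center. Since $\dim Y\leq k$, there is a
constant $C$ with
\[
\sum\nolimits_{j\geq0}h_Y(j)\exp\left(-\frac{j}{\sigma_km}\right)<Cm^{k+1}
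\qquad(m\geq1).
\]
Put $\kappa=(1+\varepsilon/2)(k+1)$. Take $m'$ from Lemma \ref{adm} for
$\sigma_k$. Since $\kappa>k+1$, we can choose $m''>m'$ with
\begin{equation}
C':=\log\big(C(m'')^{k+1}\big)<\kappa\log(m''/m'). \label{6.3}
\end{equation}
Then take $J$ from Lemma \ref{adm}. We write $Z_{\tau,m}$ for $Z_\theta$ with
$\theta=(\sigma_k,\tau,m,J)$.

As $\tau\rightarrow0$, the terms of $Z_{\tau,m''}(v^{-})$ with $v^{-}(s)>0$
tend to zero, and there remain $h_Y(j)$ terms in degree $j$. Also $Z_{\tau,m}$
increases with $m$. So for all small $\tau$
\begin{equation}
\log Z_{\tau,m}(v^{-})\leq C'\qquad(m'\leq m\leq m''). \label{6.4}
\end{equation}
Fix such a $\tau$ and define
\[
\psi(m)=\frac1\tau\Big(\min_{\Val_x}\big(\cH_{k+1}+\tau\log Z_{\tau,m}\big)
-\cH_{k+1}(v^{-})\Big).
\]
By (\ref{6.4}) and $Z_{\tau,m}\geq 1$ we have $0\leq\psi\leq C'$ on
$[m',m'']$. For any valuation $v$, with $p=p_\theta(v,\cdot)$,
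\begin{equation}
\frac{d\log Z_{\tau,m}(v)}{d\log m}
=\frac1m\sum\nolimits_sp(s)
\left(\frac{\deg s}{\sigma_k}+\frac{v(s)}\tau\right)
=-\sum\nolimits_s p(s)\log p(s)-\log Z_{\tau,m}(v). \label{6.5}
\end{equation}
This lies between $0$ and $\log\dim R_{\leq J}$, so $\psi$ is continuous. By
(\ref{6.3}) the function $\psi(m)-\kappa\log m$ is smaller at $m''$ than at
$m'$. So it attains its minimum on $[m',m'']$ at some $m>m'$. We take
\[
\theta_k=(\sigma_k,\tau,m,J),
\]
which is admissible, and we let $v$ be any minimizer for $\cH_k$ at $x$.

i) Suppose that the center $V$ of $v$ has dimension $z\geq k$. By Theorem
\ref{fib} and (\ref{6.2}), $V$ is a fiber with
\[
H^{z}\cdot V\leq((1+\varepsilon)\rho_k)^{z}\leq((1+\varepsilon)\rho_z)^{z}.
\]
This contradicts (\ref{6.1}).

ii) First let $r=k$. For $m'\leq\tilde m<m$, the choice of $m$ and the
definition of $\psi$ give
\[
\kappa\log(m/\tilde m)\geq\psi(m)-\psi(\tilde m)\geq
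\log Z_{\tau,m}(v)-\log Z_{\tau,\tilde m}(v).
\]
Letting $\tilde m\rightarrow m$, we see that (\ref{6.5}) is at most $\kappa$.
Hence $c_k(v)\leq\kappa\sigma_k$, as required.

Now let $r>k$. By (\ref{6.4}),
\[
\cH_{k+1}(v)\leq\cH_k(v)\leq\cH_k(v^{-})\leq\cH_{k+1}(v^{-})+\tau C'.
\]
Choose a basis adapted to both $v^{-}$ and $v$. Proposition \ref{min}i)--ii),
applied to $\cH_{k+1}$ and its minimizer $v^{-}$, gives
\[
\tau_r\,K\big(p_r(v^{-},\cdot),p_r(v,\cdot)\big)\leq\tau C'.
\]
So by (\ref{3.1})
\[
|c_r(v)-c_r(v^{-})|\leq\frac{J_r}{m_r}\sqrt{2\tau C'/\tau_r}.
\]
The constant $C'$ does not depend on $\tau$, and $v^{-}$ satisfies the strict
inequality in ii). So $v$ does too, provided that $\tau$ was chosen small
enough.
\end{proof}

\section{Separation of points}

We keep the assumption (\ref{6.1}) and the parameters of Theorem \ref{cut}, and
we let $\cH=\cH_1$. Let $x\neq y$ be any two generic points. We stress that the
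pair $(x,y)$ need not be generic in $X\times X$. Let $v$ and $w$ be minimizers
at $x$ and $y$ respectively. By Theorem \ref{cut}i) their centers are the
points $x$ and $y$. Choose a basis $\bs$ adapted to both, and put
\[
D=D(v,\bs).
\]
By Proposition \ref{min}i), $(X,D)$ is log canonical at $x$ and $v(D)=A(v)$. By
(\ref{5.1}) the left-hand side of (\ref{3.2}) is zero. Since $K\geq0$, this
forces
\[
w(D)\geq A(w).
\]
So the divisor built for $x$ already fails to be klt at $y$. By Theorem
\ref{cut}ii) and (\ref{6.2}), we have $D\equiv cH$ with
\begin{equation}
c<(1+\varepsilon)
\left(\frac2{\rho_1}+\frac1{\rho_2}+\ldots+\frac1{\rho_n}\right). \label{7.1}
\end{equation}
Thus:

\begin{proposition}\label{sep}
Assume (\ref{6.1}). For any generic points $x\neq y$ there is an effective
$\mathbb{Q}$-divisor $\Delta\equiv cH$, with $c$ as in (\ref{7.1}), such that
the zero set of $\cJ(\Delta)$ contains $y$ and has $x$ as an isolated point.
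\end{proposition}

\begin{proof}
Let $G_y\in|H|$ pass through $y$ and not through $x$, and let $\eta>0$ be a
small rational number. For $\delta>0$ choose a $\mathbb{Q}$-divisor $D'$ with
\[
(1-2\delta)D\leq D'\leq(1-\delta)D.
\]
Then $(X,D')$ is klt near $x$. Let $G_x$ be a general member of $|H|$ through
$x$ and put
\[
\Delta=D'+\eta(G_x+G_y).
\]
For small $\eta$ the inequality (\ref{7.1}) persists. We have
$v(G_x)\geq v(\mathfrak{m}_x)>0$ and $w(G_y)>0$. So if $\delta$ is small
compared to $\eta$, then $v(\Delta)>A(v)$ and $w(\Delta)>A(w)$, and
$\cJ(\Delta)$ vanishes at $x$ and at $y$. Finally $G_x$ is a general member of
a linear series whose only base point is $x$, and $\eta<1$. By the
Koll\'ar--Bertini theorem (\cite{L}, Example 9.2.29), $\cJ(\Delta)=\cJ(D')$ on
a punctured neighborhood of $x$, and there this ideal is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
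Write $L\sim_{\mathbb{Q}}A_0+G_0$ with $A_0$ ample and $G_0$ effective. For
small rational $\delta>0$ the $\mathbb{Q}$-divisor
\[
L'=(1-\delta)L+\delta A_0
\]
is ample, $M-L'$ is pseudo-effective, and
$(L')^{k}\cdot F\geq((1-\delta)\rho_k)^{k}$ for every fiber $F$ of dimension
$k$. Let $H=qL'$ be very ample. Then (\ref{6.1}) holds with the $\rho_k$
replaced by any strictly increasing positive numbers
\[
\rho_k'<q(1-\delta)\rho_k/(1+\varepsilon).
\]
By (\ref{1.2}) we can choose $\delta$, $\varepsilon$ and the $\rho'_k$ so that
\[
(1+\varepsilon)
\left(\frac2{\rho'_1}+\frac1{\rho'_2}+\ldots+\frac1{\rho'_n}\right)<c'<\frac1q
\]
for some rational $c'$. The divisor $M-c'H$ is big, so
$M-c'H\sim_{\mathbb{Q}}A_1+G_1$ with $A_1$ ample and $G_1$ effective. Choose
$\Bbbk$ so that $M$ and $G_1$ are also defined over $\Bbbk$.

Let $x\neq y$ be generic points. They do not lie on $G_1$. With $\Delta$ as in
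Proposition \ref{sep}, the divisor $M-\Delta-G_1$ is ample. So by Nadel's
vanishing theorem (\cite{L}, Theorem 9.4.8)
\[
H^{1}\big(X,\mathcal{O}_X(K_X+M)\otimes\cJ(\Delta+G_1)\big)=0.
\]
Hence every section of $K_X+M$ over the zero scheme of $\cJ(\Delta+G_1)$
extends to $X$. As $x$ is isolated in that scheme, some section of $K_X+M$
vanishes at $y$ and not at $x$. Thus the map given by $|K_X+M|$ is injective on
generic points. It is defined over $\Bbbk$, so generic points are dense in its
fiber through a generic point. That fiber is therefore a single point, and the
map is birational onto its image.
\end{proof}

\section{Sharpness and applications}

We first show that the coefficients in (\ref{1.2}) cannot be improved.

\begin{proposition}
Suppose that Theorem \ref{main} holds in dimension $n$ with (\ref{1.2})
replaced by $\sum c_k/\rho_k<1$, for some real numbers $c_k$. Then
\[
\sum\nolimits_k\frac{c_k}{\rho_k}\geq
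\frac2{\rho_1}+\frac1{\rho_2}+\ldots+\frac1{\rho_n}
\]
whenever $0<\rho_1\leq\ldots\leq\rho_n$.
\end{proposition}

\begin{proof}
For $1\leq l\leq n$ and $N\gg0$ let
\[
X=\mathbb{P}^{l}\times\mathbb{P}^{n-l},\qquad L=\mathcal{O}(l+1,N^{n}).
\]
The series $|K_X+L|$ contracts the first factor. Every subvariety $V$ of
dimension $k$ has $L^{k}\cdot V\geq(l+1)^{k}$. If $k>l$, then $V$ is not
contracted by the second projection, so $L^{k}\cdot V\geq N^{n}\geq N^{k}$.
Thus we may take $\rho_k=l+1$ for $k\leq l$ and $\rho_k=N$ for $k>l$. Letting
$N\rightarrow\infty$ we get
\[
c_1+\ldots+c_l\geq l+1.
\]
The assertion follows by summation by parts, as in (\ref{6.2}).
\end{proof}

Next let
\[
\mathfrak{h}_n=1+\frac12+\ldots+\frac1n\leq1+\log n.
\]

\begin{corollary}\label{log}
Let $L$ be a nef and big $\mathbb{Q}$-divisor, and let $M$ be a divisor with
$M-L$ pseudo-effective. If $|K_X+M|$ is not birational, then there is a fiber
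$F$ of some dimension $k\geq1$ with
\[
L^{k}\cdot F\leq\big((1+\mathfrak{h}_n)\,k\big)^{k}.
\]
\end{corollary}

\begin{proof}
The numbers $L^{k}\cdot F$ have bounded denominators. So if there is no such
fiber, Theorem \ref{main} applies with $\rho_k=\lambda k$ for some
$\lambda>1+\mathfrak{h}_n$.
\end{proof}

The logarithm cannot be removed, even if one asks only for a single section.
We use the simplex of Kannan and Lov\'asz \cite{KL}. (See \cite{AI} for the
dictionary between the geometry of numbers and positivity at a general point.)
Let $P\subset\mathbb{R}^{n}$ have vertices $0,e_1,2e_2,\ldots,ne_n$. Let $X$ be
a smooth projective toric variety on which $P$ and the segments $[0,e_i]$
define nef divisors $L_0$ and $F_i$. Since $i[0,e_i]\subseteq P$, the divisor
$L_0-iF_i$ is effective and supported on the boundary. If a $k$-dimensional
subvariety $V$ meets the torus, then some $k$ coordinates, with indices
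$i_1<\ldots<i_k$, are algebraically independent on it. Replacing one factor at
a time we get
\[
L_0^{k}\cdot V\geq i_1\cdots i_k\,(F_{i_1}\cdots F_{i_k}\cdot V)\geq k!\geq
(k/e)^{k}.
\]
On the other hand $H^{0}(K_X+tL_0)$ has a basis indexed by the interior lattice
points of $tP$, and there are none for $t\leq\mathfrak{h}_n$. So the factor
$1+\mathfrak{h}_n$ in Corollary \ref{log} cannot be replaced by a number
smaller than $\lfloor\mathfrak{h}_n\rfloor/e$.

Finally let $X$ be of general type. By \cite{BCHM} it has a canonical model
$X_{can}$, and after blowing up we may assume that
$\pi:X\rightarrow X_{can}$ is a morphism. The divisor $K_X-\pi^{*}K_{X_{can}}$
is effective. So from Corollary \ref{log}, with
$L=(m-1)\pi^{*}K_{X_{can}}$ and $M=(m-1)K_X$, we obtain:

\begin{corollary}
If $m\geq2$ and $|mK_X|$ is not birational, then there is a fiber $F$ of some
dimension $k\geq1$ with
\[
(\pi^{*}K_{X_{can}})^{k}\cdot F\leq
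\left(\frac{(2+\log n)\,k}{m-1}\right)^{k}.
\]
\end{corollary}

\section{Appendix: Existence of minimizers}

\begin{proposition}
For any finite list of parameters and any closed point $x$, the functional
$\cH$ attains its infimum on $\Val_x$.
\end{proposition}

\begin{proof}
If the list is empty, the trivial valuation is a minimizer. Otherwise, for an
arbitrary basis $\bs$ put
\[
\cH(v,\bs)=A(v)+\sum\nolimits_r\tau_r\log Z_r(v,\bs),
\]
so that $\cH(v)=\min_{\bs}\cH(v,\bs)$. Let $(X',E)$ be a log resolution of
$\sum_{s\in\bs}\mathrm{div}(s)$. By (\ref{2.1}) the infimum of $\cH(\cdot,\bs)$
over $\Val_x$ equals its infimum over $\Val_x(X',E)$. There the function is
continuous and at least $A$, so it attains a minimum $\Phi(x,\bs)$. This number
depends only on the following data:
\begin{enumerate}
\item the coefficients of the $E_i$ in $K_{X'/X}$ and in the pullbacks of the
divisors $\mathrm{div}(s)$;
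\item the sets $I$ for which the image of $\bigcap_{i\in I}E_i$ contains $x$.
\end{enumerate}
The bases are parametrized by a variety. By resolution of singularities,
generic smoothness and Noetherian induction, this variety is covered by the
images of finitely many varieties over which the divisors admit a simultaneous
log resolution. For these resolutions the number of the $E_i$ and the integers
in (1) are bounded. So the data (1) and (2), and with them $\Phi(x,\bs)$, take
only finitely many values. The least of these values is the minimum of $\cH$.
\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[AZ]{AZ} H. Abban, Z. Zhuang, \emph{K-stability of Fano varieties via
admissible flags}, Forum Math. Pi \textbf{10} (2022).

\bibitem[AI]{AI} F. Ambro, A. Ito, \emph{Successive minima of line bundles},
Adv. Math. \textbf{365} (2020).

\bibitem[AS]{AS} U. Angehrn, Y.-T. Siu, \emph{Effective freeness and point
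separation for adjoint bundles}, Invent. Math. \textbf{122} (1995).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan,
\emph{Existence of minimal models for varieties of log general type}, J. Amer.
Math. Soc. \textbf{23} (2010).

\bibitem[BLXZ]{BLXZ} H. Blum, Y. Liu, C. Xu, Z. Zhuang, \emph{The existence of
the K\"ahler--Ricci soliton degeneration}, Forum Math. Pi \textbf{11} (2023).

\bibitem[FO]{FO} K. Fujita, Y. Odaka, \emph{On the K-stability of Fano
varieties and anticanonical divisors}, Tohoku Math. J. \textbf{70} (2018).

\bibitem[HL]{HL} J. Han, C. Li, \emph{Algebraic uniqueness of K\"ahler--Ricci
flow limits and optimal degenerations of Fano varieties}, Geom. Topol.
\textbf{28} (2024).

\bibitem[HK]{HK} J.-M. Hwang, J. Keum, \emph{Seshadri-exceptional foliations},
Math. Ann. \textbf{325} (2003).

\bibitem[JM]{JM} M. Jonsson, M. Musta\c{t}\u{a}, \emph{Valuations and
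asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier \textbf{62}
(2012).

\bibitem[JoM]{JoM} S.-Y. Jow, E. Miller, \emph{Multiplier ideals of sums via
cellular resolutions}, Math. Res. Lett. \textbf{15} (2008).

\bibitem[KL]{KL} R. Kannan, L. Lov\'asz, \emph{Covering minima and
lattice-point-free convex bodies}, Ann. of Math. \textbf{128} (1988).

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Singularities of pairs}, Algebraic
Geometry, Santa Cruz 1995, Proc. Sympos. Pure Math. \textbf{62}, Part 1 (1997).

\bibitem[L]{L} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry II},
Springer, 2004.

\bibitem[LM]{LM} R. Lazarsfeld, M. Musta\c{t}\u{a}, \emph{Convex bodies
associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42}
(2009).

\bibitem[Mc]{Mc} J. McKernan, \emph{Boundedness of log terminal Fano pairs of
bounded index}, preprint (2002).

\bibitem[O]{O} OpenAI, preprint on Fujita's freeness conjecture (2026).

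\bibitem[R]{R} I. Reider, \emph{Vector bundles of rank 2 and linear systems on
algebraic surfaces}, Ann. of Math. \textbf{127} (1988).

\bibitem[T]{T} S. Takagi, \emph{Formulas for multiplier ideals on singular
varieties}, Amer. J. Math. \textbf{128} (2006).

\bibitem[XZ]{XZ} C. Xu, Z. Zhuang, \emph{Uniqueness of the minimizer of the
normalized volume function}, Camb. J. Math. \textbf{9} (2021).

\end{thebibliography}

\end{document}
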